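\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\se}{\mathsf e}
\newcommand{\ii}{{\rm i}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\nl}{\par\smallskip\noindent}
\newcommand{\giu}{\par\medskip\noindent}
\newcommand{\Giu}{\par\bigskip\noindent}
\newcommand{\proof}{\par\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill$\square$\par}

\title{On the measure of invariant tori in nearly--integrable\\ Hamiltonian systems without convexity}
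\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $H=h(y)+\e f(y,x)$ be a real--analytic Hamiltonian in action--angle variables, with $h$ non--degenerate in the sense of Kolmogorov or of Arnold, but not necessarily convex. For generic $f$, the points which do not lie on an invariant Lagrangian torus have measure at most $C\e|\ln\e|^a$. If $h$ is generic too, their measure is at most $C\e$, the order conjectured by Arnold, Kozlov and Neishtadt. For $h=y_1y_2$, no bound $C\e$ holds uniformly in the perturbation.
\end{abstract}

\section{Introduction and results}

By Kolmogorov's theorem \cite{K}, in the quantitative form of \cite{L}, \cite{N}, \cite{P1}, a non--degenerate real--analytic Hamiltonian
\begin{equation}\label{H}
H(y,x)=h(y)+\e f(y,x),\qquad y\in\R^n,\quad x\in\T^n=\R^n/2\pi\Z^n,
\end{equation}
has invariant tori which cover phase space up to a set of measure $O(\sqrt\e)$. These ``primary'' tori avoid the resonances. Near a simple resonance the averaged motion is typically that of a pendulum, whose librations produce further, ``secondary'' tori (see \cite{MNT}). Counting both kinds, Arnold, Kozlov and Neishtadt conjectured that in a generic system the remaining ``non--torus set'' has measure of order $\e$ \cite[Remark 6.18]{AKN}.

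\nl
For $H=\frac12|y|^2+\e f(x)$ with a generic potential, Biasco and Chierchia announced the bound $\e|\ln\e|^a$ in \cite{BC1} and proved it in \cite{BC3}. An extension to $h(y)+\e f(x)$ with $h$ strictly convex is outlined in \cite{BBCZ}, where action--dependent perturbations are left open. In \cite[Remarks (v), (vi)]{BC1} it is asked for which $h$ such a bound holds, and whether the logarithm can be removed.

\nl
{\sl We prove the conjectured upper bound $C\e$ for generic systems \eqref{H}, with no convexity assumption, and the bound $C\e|\ln\e|^a$ for every non--degenerate $h$ and generic $f$.}

\giu
{\bf The setting and the conditions on $h$}

\nl
Let $n\ge2$, let $U\subset\R^n$ be open and bounded, and let $B\subset U$ be compact. The functions $h$ and $f$ are real--analytic near $\bar U$ and $\bar U\times\T^n$, and $\omega:=\nabla h$. A {\sl KAM torus} is an analytic Lagrangian invariant torus in $U\times\T^n$ on which the flow is conjugate to a Diophantine linear flow. We denote by $\cN_\e$ the set of points of $B\times\T^n$ which lie on no KAM torus, and by ``$\meas$'' outer Lebesgue measure. For $k\in\Z^n$, $|k|$ is the 1--norm and $\|k\|$ the Euclidean norm. $\Z^n_*$ is the set of primitive integer vectors whose first non--zero component is positive.

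\giu
(H1) {\sl At each point of $U$ the $n\times(n+1)$ matrix $(h''\,|\,\omega)$ has rank $n$.}

\nl
Equivalently, at each point $h$ is Kolmogorov non--degenerate or iso--energetically non--degenerate.

\giu
(H2) {\sl There are $\nu,C>0$ such that, for all $k\in\Z^n_*$ and $l\in\Z^n$,
$$
\int_{\Sigma_{k,l}}|k\cdot h''(y)k|^{-\nu}\le C(|k|+|l|)^C,\qquad
\Sigma_{k,l}:=\{y\in U:\ \omega\cdot k=\omega\cdot l=0\}.
$$}
The integral is with respect to Hausdorff measure of dimension $n-1$ if $l\in\Z k$, and $n-2$ otherwise.

\giu
{\bf The class $\cP$ of perturbations}

\nl
For $k\in\Z^n_*$ let $F_k(y,\theta):=\sum_{q\ne0}f_{qk}(y)e^{\ii q\theta}$, where the $f_l(y)$ are the Fourier coefficients of $f$. {\sl We say that $f\in\cP$ if, for some $b>0$,}
\begin{equation}\label{P}
\max_{\theta\in\R}|F_k(y,\theta)|\ge e^{-b|k|}\qquad\mbox{for all } y\in U,\ k\in\Z^n_* .
\end{equation}
For $s>0$, let $\mathcal B_s$ be the Banach space of real $f$ whose coefficients are holomorphic on the complex $s$--neighborhood $U_s$ of $U$, with norm $\sup_l\sup_{U_s}|f_l|e^{s|l|}$. A Borel subset of $\mathcal B_s$ is {\sl prevalent} if some compactly supported probability measure gives full mass to all its translates.

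\Giu
{\bf Theorem}\\ {\sl
{\bf (a)} Assume {\rm(H1)}, and let $f$ belong to $\cP$ or be a trigonometric polynomial in $x$. There are $C,\e_0>0$ such that
$$\meas\cN_\e\le C\e|\ln\e|^{9n+10},\qquad 0<\e<\e_0 .$$
For trigonometric polynomials, $C$ and $\e_0$ depend on $f$ only through its degree and a bound for its coefficients on a fixed complex neighborhood of $\bar U$.

\nl
{\bf (b)} Assume {\rm(H1)} and {\rm(H2)}, and let $f\in\cP$. There are $C,\e_0>0$ such that
$$\meas\cN_\e\le C\e,\qquad 0<\e<\e_0 .$$
{\bf (c)} $\cP\cap\mathcal B_s$ contains an open dense subset of $\mathcal B_s$ and is prevalent. For every $h$, the function $h+\frac t2|y|^2+v\cdot y$ satisfies {\rm(H2)} for almost all $(t,v)\in\R\times\R^n$.

\nl
{\bf (d)} The logarithmic factor in the uniform bound of {\bf(a)} cannot be replaced by a constant: if $U=(-2,2)^2$, $B=[-1,1]^2$, $h=y_1y_2$ and $f=\cos x_1+\sqrt\e\cos x_2$, then $\e^{-1}\meas\cN_\e\to\infty$ as $\e\to0$.}

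\Giu
{\bf Comments and remarks}

\begin{itemize}
\item[(i)] (H1) and (H2) hold if $h$ is strictly convex or quasi--convex on $\bar U$. They also hold for $h=\frac12Ay\cdot y$, with $A$ invertible of any signature, if $|Ak\cdot k|\ge c|k|^{-C}$ for all $k\ne0$. The classes of potentials used in \cite{BC1} and \cite{BC3} are contained in $\cP$. The functions $F_k$ may have degenerate critical points, which in general cannot be avoided when $f$ depends on $y$.

\item[(ii)] Without convexity the coefficient $k\cdot h''k$ of the kinetic energy of the resonant pendulum may vanish. The resonant zone then becomes thin, but the actions make long excursions along it and may cross other resonances. Condition (H2) makes such crossings rare. In {\bf(d)} the coefficient vanishes identically, so the resonance is one of Nekhoroshev's ``superconductivity channels'' (see \cite{BK}).

\item[(iii)] The scheme ``average, pass to action--angle variables, check the twist, apply KAM'' is that of \cite{BC1}, \cite{BC3}, as is the idea of deducing the twist from analyticity and from the singularities of the action. Here we add a covering at all scales, estimates adapted to the zeros of $k\cdot h''k$, and a twist estimate which is uniform near degenerate critical points. The last is a monodromy argument in the spirit of Picard--Lefschetz theory. Part {\bf(d)} rests on scattering at a resonance \cite{NV} and on the method of standard curves \cite{D}.

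\item[(iv)] We do not prove {\bf(a)} or {\bf(b)} for {\sl every} $f$, nor the lower bound of order $\e$ for generic systems. In {\bf(d)} the perturbation depends on $\e$, and we give no example with a fixed $f$. The exponent in {\bf(a)} is not optimized.
\end{itemize}

\section{Proof of the Theorem}

Positive constants $c,C$ may change from line to line and do not depend on $\e$ or on the indices $j,k$ below. We write $X\asymp Y$ for $cY\le X\le CY$. The large constants $C_0,C_1,\Lambda,C_2,C_3,j_0$ are fixed in this order. We use four known results.

\giu
{\bf (NF)} (\cite[Normal Form Lemma]{P2}) {\sl Let $h,f$ be holomorphic on the complex $\varrho$--neighborhood $D_\varrho$ of $D\subset\R^n$, with $|h''|\le C$ and $\|f\|_{\varrho,s}:=\sup_{D_\varrho}\sum_l|f_l|e^{s|l|}\le C$. Let $\mathcal L\subset\Z^n$ be a lattice, and let $|\omega\cdot l|\ge\alpha$ on $D$ for all $l\notin\mathcal L$ with $|l|\le K$. Assume $Ks\ge6$, $\varrho\le c\alpha/K$ and $\e\le c\alpha\varrho/K$. Then there is a real--analytic symplectic embedding $\Phi$ of $D_{\varrho/2}\times\{|\Im x|<s/6\}$, moving the actions by at most $C\e K/\alpha$, such that $H\circ\Phi=h+\e G+\e f_*$, where $G$ has harmonics only in $\mathcal L$ and
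$$
\Big\|G-\sum_{l\in\mathcal L,\,|l|\le K}f_le^{\ii l\cdot x}\Big\|_{\varrho/2,s/6}\le\frac{C\e K}{\alpha\varrho},\qquad
\|f_*\|_{\varrho/2,s/6}\le Ce^{-Ks/6}.
$$}
{\bf (KAM)} (a special case of \cite[Theorem 1]{BC2}) {\sl There is $C_*=C_*(n)$ with the following property. Let $R\ge2$ and let $E(I)+F(I,\varphi)$ be real--analytic for $|I-I_0|_\infty<2/R$, $|\Im\varphi|<1/R$, with $|E''|\le R$, $|\det E''|\ge1/R$ and $|F|\le\vartheta\le R^{-C_*}$. Then the real points with $|I-I_0|_\infty<1/R$ which lie on no KAM torus have measure at most $R^{C_*}\sqrt\vartheta$.}

\giu
{\bf (TD)} (Taylor domination) {\sl If $g(z,t)=\sum_\alpha g_\alpha(t)z^\alpha$ is analytic near $\{0\}\times\mathcal T$, with $\mathcal T$ a compact subset of a Euclidean space, there are $N,C$ such that $|g_\alpha(t)|\le C^{|\alpha|+1}\max_{|\beta|\le N}|g_\beta(t)|$ on $\mathcal T$ for all $\alpha$.} This follows from the Noether property and division with bounds \cite[Theorem II.D.2]{GR}; compare \cite{FY}.

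\giu
{\bf (C)} (Cartan's estimate, \cite[Ch.~I]{Le}) {\sl If $g$ is holomorphic with $|g|\le1$ for $|z|<3$, and $\max_{|z|\le1}|g|\ge e^{-D}$ with $D\ge1$, then $\meas\{x\in[-1,1]:|g(x)|\le e^{-L}\}\le Ce^{-cL/D}$.}

\Giu
We prove {\bf parts (a) and (b)} together, in six steps.

\nl
By compactness we may take for $B$ a small neighborhood of a point. If $\det h''=0$ at that point, we replace $H$ by $e^H=e^h+\e e^hf+O(\e^2)$, which has the same KAM tori. The Hessian $e^h(h''+\omega\otimes\omega)$ is invertible there by (H1), and the other hypotheses are preserved. So we allow an extra term $O(\e^2)$ in $H$, and assume that $y\mapsto\omega$ is biholomorphic onto a complex neighborhood of a closed real ball $\Omega\subset\omega(U)$ which contains $\omega(B)$ in its interior.

\giu
{\sl Step 1. The zeros of $k\cdot h''k$}

\nl
Given $k\in\Z^n_*$, let $\se:=k/\|k\|$ and write
$$
y=p\,\se+\xi,\qquad \omega=\phi\,\se+w\qquad(\xi,w\in\se^\perp),\qquad \theta=k\cdot x,\qquad m=\partial_p^2h .
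$$
We use $(\phi,w)$ as coordinates, and denote by $y(w)$ and $m(w)$ the values of $y$ and $m$ at $(0,w)$. For small constants $d_1\ll d_0$, for $w\in\se^\perp\cap\Omega$ and for $\eta>0$, set
$$
M(w,d):=\max_{w'\in\se^\perp\otimes\C,\ |w'-w|\le d}|m(w')|,\qquad
d_\eta(w):=\max\{d\le d_0:\ d^2M(w,d)\le\eta\},
$$
$$
Y_\eta:=\{w:\ d_\eta(w)\le d_1,\ \ M(w,d_\eta(w))>2|m(w)|\}.
$$
Clearly $d_\eta\le d_{L\eta}\le\sqrt L\,d_\eta$ for $L\ge1$.

\begin{lemma}\label{zeros}
{\rm(i)} $M(w,Ld)\le CL^NM(w,d)$ if $L\ge1$ and $Ld\le d_0$.\quad
{\rm(ii)} $\int_{Y_\eta}dw/d_\eta(w)\le C$.
\end{lemma}

\proof
Apply (TD) to $m$, taking as parameters the base point and an orthonormal frame with first vector $\se$. For $d\le d_0$ we get $M(w,d)\asymp\max_{|\alpha|\le N}|\partial^\alpha m(w)|d^{|\alpha|}$, and the Taylor terms of order greater than $N$ contribute at most $Cd\,M(w,d)$. This gives (i).

Let $w\in Y_\eta$ and $d=d_\eta(w)$. Then $|\partial^\alpha m(w)|d^{|\alpha|}\ge cM(w,d)$ for some $\alpha$ with $1\le|\alpha|\le N$. Writing $\partial^\alpha m=\partial_ig$, with $g$ a derivative of $m$, we have $0\ne|\partial_ig(w)|\ge c|g(w)|/d$.

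Fix $\alpha$, $i$ and a line parallel to the $i$--th axis on which $g\not\equiv0$. By (TD) applied to $g$ along lines, and by the Jensen and Borel--Carath\'eodory inequalities, $|\partial_ig/g|\le C+\sum_q|w-w_q|^{-1}$ on this line, with at most $C$ points $w_q$, which may be taken real. So the points under consideration satisfy $|w-w_q|\le Cd_\eta(w)$ for some $q$. By (i), those attached to the same $w_q$ have comparable values of $d_\eta$. Hence they contribute at most $C$ to the integral along the line, and Fubini's theorem gives (ii).
\qed

\giu
{\sl Step 2. A covering at all scales}

\nl
For an integer $j$ put
$$
r_j=2^j,\qquad K_j=j^3,\qquad\varrho_j=r_j\sqrt\e,\qquad\alpha_j=C_0K_j\varrho_j .
$$
Let $D_j$ be the set of $y\in\omega^{-1}(\Omega)$ such that $|\omega\cdot k|,|\omega\cdot l|\le\alpha_j$ for two independent integer vectors with $|k|,|l|\le K_j$. Then $\meas D_j\le CK_j^{2n+2}\varrho_j^2$. In particular $\meas D_{j_0}\le C\e$, and we discard this set.

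Let $j_1\le C|\ln\e|$ be the largest $j$ with $j^7\varrho_j\le1$. The {\sl balls of stage $j$} have radius $\varrho_j$. Their centers form a maximal $\varrho_j$--separated subset of $B\cap D_{j+1}\setminus D_j$ if $j_0\le j<j_1$, and of $B\setminus D_{j_1}$ if $j=j_1$. Together they cover $B\setminus D_{j_0}$. If $C_0$ is large and $\sB$ is of stage $j$, the concentric ball $3\sB$ misses $D_{j-1}$ and, for $j<j_1$, lies in $D_{j+2}$. Hence {\sl the balls $3\sB$ of all stages have bounded overlap}.

We now drop the index $j$. There is at most one $k\in\Z^n_*$ with $|k|\le K$ and $|\omega\cdot k|\le\alpha$ at the center of $\sB$. If it exists we call $\sB$ {\sl $k$--resonant}, and we put
$$
\e_k:=\e|k|^{-n-1},\qquad\varrho':=\varrho K^{-n-1},\qquad
\Psi_k:=\sum_{i\ge0}2^{-\gamma i}\,\frac{{\bf 1}_{Y_\eta}}{d_\eta}\Big|_{\eta=2^i\e_k}.
$$
Here $\gamma>0$ is a small constant if $f\in\cP$, and $\gamma=0$ if $f$ is a trigonometric polynomial.

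\begin{proposition}\label{local}
The measure of $\cN_\e\cap(\sB\times\T^n)$ is at most $Cr^{-10}\varrho^n$, plus, if $\sB$ is $k$--resonant,
\begin{equation}\label{loc}
C\int_{\se^\perp\cap\,\omega(3\sB)}\Big[\e_k\Psi_k(w)+\frac{\e}{\varrho'}\Big(1+\frac{\varrho'^2M(w,\varrho')}{\e}\Big)^{-\gamma}\Big]dw .
\end{equation}
\end{proposition}

Let us deduce {\bf(a)} and {\bf(b)}. The terms $r^{-10}\varrho^n$ add up to at most $C\sum_jr_j^{-10}\meas D_{j+2}+Cr_{j_1}^{-10}\le C\e$. By Lemma~\ref{zeros} and bounded overlap, the terms with $\Psi_k$ add up to at most $C\sum_k\e_k\le C\e$ if $\gamma>0$. If $\gamma=0$ they give at most $C\e|\ln\e|$, since $Y_\eta$ is empty for $\eta\ge C$.

Consider the last term of \eqref{loc} at a stage $j<j_1$. Since $3\sB\subset D_{j+2}$, each $w$ satisfies $|w\cdot l|\le CK\varrho$ for some $l\notin\Z k$ with $|l|\le CK$. The component of $l$ orthogonal to $k$ has length at least $1/K$. So $w$ is within $CK^2\varrho$ of its projection $\bar w$ on $k^\perp\cap l^\perp$, and $M(w,\varrho')\ge K^{-C}|m(\bar w)|$ by Lemma~\ref{zeros}. The whole stage therefore contributes at most
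$$
C\e K^{n+3}\sum_{|k|,|l|\le CK}\int_{k^\perp\cap l^\perp\cap\Omega}\big(1+r^2K^{-C}|m(\bar w)|\big)^{-\gamma}d\bar w .
$$
This is always at most $C\e K^{3n+3}$. Under (H2), with $0<\gamma\le\nu$, it is at most $C\e K^Cr^{-2\gamma}$. At the stage $j_1$ we integrate over all of $k^\perp\cap\Omega$ and use $\varrho\ge cj_1^{-7}$; the same two bounds follow. Summing over $j$ gives {\bf(a)} and {\bf(b)}. It remains to prove the Proposition.

\giu
{\sl Step 3. Averaging and reduction to a twist estimate}

\nl
Apply (NF) on $4\sB$, with width $8\varrho$, threshold $\alpha/2$ and $\mathcal L=\Z k$ (or $\mathcal L=\{0\}$ if $\sB$ is not resonant). The actions move by $O(\varrho/r^2)$, so $\Phi(2\sB\times\T^n)\supset\sB\times\T^n$. It suffices to estimate the non--torus set of
$$
H\circ\Phi=H_0+O(\e e^{-cK}),\qquad H_0=h(y)+\e G(y,\theta),
$$
in $2\sB\times\T^n$. If $\sB$ is not resonant, then $G=G(y)$ and $H_0''=h''+O(r^{-2})$. Rescaling the actions by $\sqrt\e$ and applying (KAM) gives the claim.

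From now on $\sB$ is $k$--resonant. For some fixed $\sigma>0$, the Fourier coefficients of $G$ in $\theta$ satisfy
\begin{equation}\label{G}
|G_q|\le Ce^{-4\sigma|q||k|},\qquad|G_q-f_{qk}|\le Cr^{-2}e^{-4\sigma|q||k|}.
\end{equation}
On a complex ball of radius $O(\varrho')$ centered in $3\sB$, the average $G_0$ varies by $O(K^{-n-1})$. On such a ball we can therefore write
\begin{equation}\label{g}
H_0=h+{\rm const}+\e_kg(y,\theta),\qquad|g|\le C,\quad|\partial_\theta g|\le Ce^{-\sigma|k|}\quad\mbox{for }|\Im\theta|\le2\sigma|k| .
\end{equation}
For fixed $\xi$, consider the connected level curve of $H_0$ through a given point of the $(p,\theta)$--cylinder. Let $R:=\exp(j^{5/2})$. We call the point {\sl admissible} if

\nl
(A1) the curve is compact, lies over the open ball $3\sB$, and $\sqrt\e|\partial_pH_0|+|\partial_\theta H_0|>\e/R$ on it;

\nl
(A2) $|\det E''|>1/R$ at this curve, where $E(I,\xi)$ is the energy as a function of $I=\frac1{2\pi}\oint p\,d\theta$ and $\xi$.

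\nl
The admissible points form an open set. For $j\ge j_0$ we have $\exp(C\ln^2r)\le R$ and $R^C\le e^{cK}$.

\begin{lemma}\label{adm}
The admissible points which lie on no KAM torus of $H\circ\Phi$ have measure at most $r^{-10}\varrho^n$.
\end{lemma}

\proof
Take $A\in GL(n,\Z)$ with first row $k$ and $|A^{\pm1}|\le CK^C$. Put $y=y_0+\sqrt\e A^T(u,\hat u)$, where $y_0$ is the center of $\sB$, put $(\theta,\hat x)=Ax$, and divide the Hamiltonian by $\e$. The lines $\xi={\rm const}$ become the lines $\hat u={\rm const}$. Up to an affine function of $\hat u$, which affects neither level curves nor Hessians, $H_0/\e$ is holomorphic and bounded by $R$ within distance $1/R$ of the real domain.

By (A1), an admissible curve has an embedded tubular neighborhood of width $R^{-C}$. Hence its length is at most $R^C$, and its constant speed parametrization by $\vartheta\in\T$ extends to a strip of width $R^{-C}$. Moving along the normals, the implicit function theorem gives a parametrization $(u,\theta)(\vartheta;E,\hat u)$ of the nearby level curves. The period lies between $R^{-C}$ and $R^C$, so we may replace $E$ by $I'=\frac1{2\pi}\oint u\,d\theta$. With $S=\int_0^\vartheta u\,\partial_\vartheta\theta\,d\vartheta$, the angles conjugate to $(I',\hat u)$ are
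$$
\varphi_1=S_{I'}-u\,\theta_{I'},\qquad\hat\varphi=\hat x+S_{\hat u}-u\,\theta_{\hat u}.
$$
The derivative $\partial_\vartheta\varphi_1$ is the Jacobian of $(I',\vartheta)\mapsto(u,\theta)$, whose modulus lies between $R^{-C}$ and $R^C$. Thus the action--angle map is holomorphic on a complex neighborhood of size $R^{-C}$, where its differential and the inverse of its differential are bounded by $R^C$.

The actions $(I,\xi)$ and $\sqrt\e(I',\hat u)$ differ by an affine map of determinant $\pm1$, so the twist determinant is the one in (A2). By (KAM), a ball of radius $R^{-C}$ around an admissible point contains non--torus points of measure at most $R^Ce^{-cK}$. At most $R^C$ such balls are needed.
\qed

\giu
{\sl Step 4. Points away from the resonance}

\nl
Let $\hat d_\eta:=\min\{d_\eta,\varrho'\}$ and $\eta_1:=C_1\e_k$. Note that $\hat d_{\eta_1}\ge c_1\sqrt{\eta_1}$, with $c_1$ independent of $C_1$.

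\begin{lemma}\label{rot}
If $y\in2\sB$ has coordinates $(\phi_0,w_0)$ with $|\phi_0|\ge\eta_1/\hat d_{\eta_1}(w_0)$, then $(y,\theta)$ is admissible for every $\theta$.
\end{lemma}

\proof
In this proof the constants do not depend on $C_1$. Let $d:=\max\{\eta_1/|\phi_0|,c_1\sqrt{\eta_1}\}\le\hat d_{\eta_1}(w_0)$ and $\beta:=\eta_1/d\le\min\{|\phi_0|,Cd\}$. On the complex slab
$$|\phi-\phi_0|\le\beta/2,\qquad|w-w_0|\le d$$
we have $|m|\le C\beta/d$. Indeed, either $\beta\asymp d$, or $\beta=|\phi_0|$ and $|m|\le M(w_0,d)+C\beta$. The vector field $\partial_p$ has components $(m,O(1))$ in the coordinates $(\phi,w)$. So, on smaller concentric slabs, a derivative $\partial_p$ costs a factor $C/d$, a derivative $\partial_\xi$ costs $C/\beta$, and the points $y+u\se$ with $|u|\le cd$ remain in the original slab.

By Rouch\'e's theorem, the equation $(h+\e_kg)(y+u\se,\theta)=h(y)$ has a holomorphic solution $u(y,\theta)$ with $|u|\le C\e_k/|\phi_0|\le Cd/C_1$. This describes the level curves. On them $|\partial_pH_0|\ge|\phi_0|/4\ge\sqrt\e/r$, which gives (A1).

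Let $\bar u(y)$ be the average of $u$ in $\theta$. Then $I=p+\bar u(y)$ and $E=h(y)+{\rm const}$, so
$$
E_I=\frac{\phi}{1+\bar u_p}=\phi+O(\beta/C_1),\qquad E_\xi=w-E_I\bar u_\xi=w+O(d/C_1).
$$
By Cauchy estimates in the variables $(\phi/\beta,w/d)$, the map $(\phi,w)\mapsto(E_I,E_\xi)$ has Jacobian $1+O(1/C_1)$. So does the map $y\mapsto(I,\xi)$. Hence $\det E''=(1+O(1/C_1))\det h''$.
\qed

\giu
{\sl Step 5. The pendulum}

\nl
Call $w$ {\sl $\eta$--regular} if $d_\eta(w)\le\varrho'$ and $M(w,d_\eta(w))\le2|m(w)|$. This property persists when $\eta$ decreases. If $w_0$ is $\eta$--regular and $m_0=m(w_0)$, then $|m_0|d_\eta^2\asymp\eta$ and, by the Schwarz lemma,
\begin{equation}\label{slab}
|m-m_0|\le|m_0|/5\qquad\mbox{for }|\phi|\le|m_0|d_\eta,\quad|w-w_0|\le d_\eta/30 .
\end{equation}

\begin{lemma}\label{pend}
Let $w_0\in\se^\perp\cap\omega(\frac52\sB)$ be $\eta$--regular, with $\lambda:=\sqrt{\eta/\e_k}$ large enough. The non--admissible points $(y(w_0)+u\se,\theta)$ with $|u|\le4\sqrt{\eta_1/|m_0|}$ have area at most $C\sqrt{\e_k/|m_0|}\,\lambda^{-1-2\gamma}$ in the $(u,\theta)$--cylinder.
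\end{lemma}

\noindent{\bf Proof of Proposition \ref{local}.}
Let $\eta(w)$ be the least of the numbers $\eta=2^i\e_k$, $i\ge0$, for which $w$ is not $\eta$--regular, and let
$$
\Xi(w):=\frac{\e_k}{\hat d_{\eta(w)}(w)}\Big(\frac{\e_k}{\eta(w)}\Big)^\gamma .
$$
Either $d_{\eta(w)}\le\varrho'$ and $w\in Y_{\eta(w)}$, or $d_{\eta(w)}>\varrho'$ and $\eta(w)\ge\varrho'^2M(w,\varrho')$. So $\Xi$ is at most a constant times the integrand of \eqref{loc}. By Lemma~\ref{adm} it suffices to bound the measure of the non--admissible points by $C\int\Xi$. By Lemma~\ref{rot} these points satisfy $|\phi|<\eta_1/\hat d_{\eta_1}(w)$.

If $w$ is not $C_3\e_k$--regular, this range of $\phi$ has length at most $C\Xi(w)$.

If $w$ is $C_3\e_k$--regular, then $|\phi|\le\sqrt{2\eta_1|m(w)|}$. By \eqref{slab}, as $C_3\gg C_1$, moving along $\se$ we reach the resonance. The point is thus $y(w_0)+u\se$, where $|u|\le4\sqrt{\eta_1/|m(w_0)|}$ and $w_0$ is $cC_3\e_k$--regular. Apply Lemma~\ref{pend} with $\eta=\eta(w_0)/2$. The map $(u,w_0)\mapsto y(w_0)+u\se$ has Jacobian $|m(w_0)/\det h''|$, by \eqref{N} below. So these points have measure at most
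$$C\int\sqrt{\e_k|m(w_0)|}\,\lambda^{-1-2\gamma}dw_0\le C\int\Xi(w_0)\,dw_0 .\eqno\square$$

\nl
{\bf Proof of Lemma \ref{pend}.}
Changing the sign of $H$ if necessary, assume $m_0>0$. Note that $\lambda^2\le C\varrho'^2/\e_k\le Cr^2|k|^{-n-1}$ and $m_0\ge r^{-2}$. Put
$$
d=c\,d_\eta(w_0),\qquad w=w_0+d\,\zeta,\qquad y=y(w)+\sqrt{\e_k/m_0}\;v\,\se,\qquad|\zeta|\le1,\quad|v|\le c\lambda,
$$
with $c$ so small that these complex points lie in the slab \eqref{slab}. Write $y(w)=p(w)\se+\xi(w)$. The matrix $\mathsf N=\partial\xi/\partial w$ is the compression of $(h'')^{-1}$ to $\se^\perp$. It is symmetric and bounded, and by Jacobi's identity for complementary minors
\begin{equation}\label{N}
\det\mathsf N=m(w)/\det h'',\qquad\mbox{so that}\qquad\mathsf Q:=\e_kd^{-2}\mathsf N^{-1}=O(\lambda^{-2}).
\end{equation}

{\sl Normal form.} Up to a constant,
$$
\frac{H_0-h(y(w))}{\e_k}=\frac{m(w)}{2m_0}v^2\big(1+O(v/\lambda)\big)+g,\qquad\partial_v^ig=O(\lambda^{-i}).
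$$
This function of $v$ has a non--degenerate critical point $v=O(1/\lambda)$. Write the critical value as $W(\zeta)+V(\theta,\zeta)$, where $V$ has zero average in $\theta$; both terms are bounded. Taking a square root, we obtain a coordinate $P$ such that, on any fixed bounded complex domain of $P$,
$$
H_0=h(y(w))+\e_k\big(W(\zeta)+z\big)+{\rm const},\qquad z:=P^2+V(\theta,\zeta),
$$
$$
v=\Upsilon(P,\theta,\zeta)=\sqrt{2m_0/m(w)}\,P+O(1/\lambda).
$$
The points in the statement have $\zeta=0$ and $|P|\le C$. By \eqref{G} and \eqref{g}, for $|\Im\theta|\le2\sigma|k|$,
\begin{equation}\label{V}
|V(\theta,\zeta)|\le Ce^{-\sigma|k|},\qquad V(\theta,0)=|k|^{n+1}F_k(y(w_0),\theta)+O(\lambda^{-2}).
\end{equation}
Below, $V$ and all derivatives are evaluated at $\zeta=0$. Put
$$
\delta:=\max_\R|V|,\qquad
\bar\delta:=\begin{cases}\max\{e^{-\sigma|k|},\lambda^{-1/2}\}&\mbox{if }f\in\cP,\\ 1&\mbox{for trigonometric polynomials,}\end{cases}
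\qquad\tau_*:=C_2\bar\delta^2\lambda^{-2}.
$$
If $f\in\cP$, then \eqref{P} and \eqref{V} give, according as $e^{-b|k|}\ge1/\lambda$ or not,
\begin{equation}\label{alt}
\delta\ge\tfrac12e^{-b|k|}\ge1/(2\lambda)\qquad\mbox{or}\qquad\bar\delta\le\lambda^{-c}.
\end{equation}

{\sl A compact family of potentials.} Suppose that $\delta\ge\bar\delta^2\lambda^{-2}$. We claim that the Fourier coefficients of $V$ satisfy $|V_q|\le C\delta e^{-\sigma|q|}$. For trigonometric polynomials this is immediate from \eqref{V}. For $f\in\cP$ we have $\delta\ge\lambda^{-3}$, hence $\delta\ge\frac12e^{-3b|k|}$ in both cases of \eqref{alt}. The claim follows from $|V_q|\le\delta$ for $|q|\le3b/\sigma$, and from $|V_q|\le Ce^{-2\sigma|q||k|}$ for the other $q$.

Thus $V/\delta$ belongs to a fixed compact family of non--constant holomorphic functions on $|\Im\theta|<\sigma$. By compactness and Weierstrass preparation there are $N$ and $c_0$ such that:

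\nl
(F1) $V$ has at most $N$ critical points per period in $|\Im\theta|\le\sigma/2$, counted with multiplicity. We denote by $\cC$ the set of their values.

\nl
(F2) For real $z$ and $t\le c_0\delta$, each component of $\{|V-z|<t\}$ which meets $\R$ has diameter less than $\min\{1,\sigma/4\}$.

\nl
(F3) $\meas\{\theta\in\T:|V-z|\le t\}\le C(t/\delta)^{1/(N+1)}$ for real $z$. Moreover $|V'|\ge c\delta t^N$ at the real points whose distance from the critical points is at least $t$, for $t\le1$.

\smallskip
{\sl Discarded energies.} If $c_0\delta<\tau_*$ we discard the points with $z\le\max V+\tau_*$. Their area in the $(P,\theta)$--cylinder is at most $C\sqrt{\tau_*}$. Otherwise we discard the points with $\dist(z,\cC)\le\tau_*$. For fixed $\theta$ and real $z'$, the set of $P$ with $|P^2+V-z'|\le\tau_*$ has length at most $C\min\{\sqrt{\tau_*},\tau_*|V-z'|^{-1/2}\}$. We split at $|V-z'|=\sqrt{\tau_*\delta}$ and use (F3). In both cases the discarded area is at most
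$$
C\sqrt{\tau_*}\min\{1,(\tau_*/\delta)^c\}\le C\lambda^{-1-2\gamma},
$$
where for $f\in\cP$ we use \eqref{alt} and take $\gamma$ small. On the remaining level curves $|P|+|V'|\ge\lambda^{-C}$, by (F3), so (A1) holds. It remains to check (A2).

\smallskip
{\sl The twist determinant.} Up to a constant, $I=\sqrt{\e_k/m_0}\,J(z,\zeta)$, where
\begin{equation}\label{J}
J=\frac1{2\pi}\int_\Gamma\Upsilon\big(\sqrt{z-V},\theta,\zeta\big)\,d\theta .
\end{equation}
For a libration, $\Gamma$ is a contour around the segment between the turning points. For a rotation, $\Gamma=[0,2\pi]$, and one must add to $J$ the function $\sqrt{m_0/\e_k}\,(p(w)-p(w_0))=O(\lambda)$ of $\zeta$. The differential of $h(y(w))$ with respect to $\xi$ is $w$. Hence
$$
E_I=\sqrt{\e_km_0}\,/J_z,\qquad E_\xi=w_0+d\,\big[\zeta+\mathsf Q(\nabla W-J_\zeta/J_z)\big].
$$
Differentiate in $(z,\zeta)$. The terms in which the denominator $J_z$ of $E_\xi$ is differentiated are multiples of the differential of $E_I$, and do not affect the determinant. Using \eqref{N} we find
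\begin{equation}\label{twist}
\det E''=-\frac{\Delta\,\det h''}{J_z^{\,n+2}},\qquad
\Delta:=\det\begin{pmatrix}J_{zz}&J_{z\zeta}^T\\-\mathsf QJ_{z\zeta}&\mathsf S\end{pmatrix},
\end{equation}
where $\mathsf S:=J_z\big({\rm Id}+\partial_\zeta(\mathsf Q\nabla W)\big)-\partial_\zeta(\mathsf QJ_\zeta)$. When $\mathsf S$ is invertible,
$$
\Delta=(J_{zz}+\cR)\det\mathsf S,\qquad\cR:=J_{z\zeta}^T\mathsf S^{-1}\mathsf QJ_{z\zeta}.
$$
Let $\Gamma$ be any union of arcs in $|\Im\theta|\le\sigma/2$ on which $ct\le|z-V|\le C$. Put $T_0=\int_\Gamma|z-V|^{-1/2}|d\theta|$ and $T_1=\int_\Gamma|z-V|^{-3/2}|d\theta|$, so that $cT_0\le T_1\le CT_0/t$. The $\zeta$--derivatives of $V$ are $O(\bar\delta)$. Differentiating \eqref{J} under the integral sign gives
\begin{equation}\label{der}
\begin{array}{c}
|J_z|+|J_\zeta|\le CT_0,\quad|J_{zz}|\le CT_1,\quad|J_{z\zeta}|\le C(T_0+\bar\delta T_1),\quad|J_{\zeta\zeta}|\le C(T_0+\bar\delta^2T_1),\\[4pt]
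\mathsf S=J_z\,{\rm Id}+O(\kappa T_0),\qquad\kappa:=\lambda^{-1}+\bar\delta^2\lambda^{-2}/t .
\end{array}
\end{equation}
For $t\ge c\tau_*$, the number $\kappa$ is as small as we wish if $C_2$ and $\lambda$ are large.

For rotations, $|J_z|\asymp T_0\ge c$ and $|J_{zz}|\asymp T_1$, because the integrands have constant sign. The added function of $\zeta$ changes $\mathsf S$ by $O(1/\lambda)$ only. Thus $\cR=O(\kappa T_1)$ and $|\Delta|\ge c$.

For librations we prove in Step 6 the following statement.

\nl
$(*)$ {\sl Let $\tau_*\le c_0\delta$, and consider a libration of energy $z_0$ with $\dist(z_0,\cC)\ge\tau_*$. There is $\tau_0\in[\tau_*,C]$ such that $J_z$ and $\Delta$ are holomorphic and bounded by $\lambda^C$ for $|z-z_0|<\tau_0/8$, and $\max_{|z-z_0|\le\tau_0/24}|\Delta|\ge\lambda^{-C}$.}

\nl
The librations which were not discarded are covered by at most $C/\tau_*$ such real energy intervals, and the area element is $\asymp J_z\,dz$. By (C), we have $|\Delta|\ge\exp(-C\ln^2\lambda)$ outside a set of area $\lambda^{-2}$. Since $|J_z|\le\lambda^C$ and $\lambda\le Cr$, (A2) now follows from \eqref{twist}.
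\qed

\giu
{\sl Step 6. The twist of librations: proof of $(*)$}

\nl
A {\sl well} of energy $z$ is the closure of a bounded component of $\{\theta\in\R:V<z\}$. For real $z$ and $t\le c_0\delta$, a {\sl $(z,t)$--island} is a component of the complex set $\{|V-z|<t\}$ which meets $\R$. By (F2) and the maximum principle, an island is simply connected and symmetric, and $V$ maps it properly onto a disk, with some degree $q\le N+1$.

We call an island {\sl singular} unless $q=1$, or $q=2$ and its critical point is a real minimum. An island containing a singular one is singular. For a well of energy $z$, let $\tau(z)$ be the supremum of the $t\le c_0\delta$ such that the well meets no singular $(z,t)$--island. Then $\tau_0:=\tau(z_0)\ge\tau_*$. As long as $\tau>0$ the well can be continued to higher energies, and $\tau$ is 1--Lipschitz along the continuation.

\smallskip
{\sl Upper bounds.} Let $t\in[\tau(z)/4,\tau(z)/2]$. The $(z,t)$--islands which meet the well are either two islands of degree one around its ends, or one island of degree two containing it. In \eqref{J} take for $\Gamma$ their boundaries, together with the rest of the well run in both directions. Then $|z-V|\ge t$ on $\Gamma$, and by the coarea formula we can choose $t$ so that $\Gamma$ has length at most $C/t$. By \eqref{der}, if $\tau(z)\ge c\tau_*$, then $J_z$ and $\Delta$ are holomorphic and bounded by $\lambda^C$ in the disk of radius $\tau(z)/8$ around $z$.

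\smallskip
{\sl A nearby cluster of critical values.} Let $\Lambda$ be a large constant. We claim that there are $z_*\in\R$, $t\asymp\tau_0$ and $z_1=z_*\pm t\in[z_0,z_0+C\tau_0]$, with constants depending on $\Lambda$, such that:

\nl
-- $\tau\ge c\tau_0$ on $[z_0,z_1]$, and $\Lambda t\le c_0\delta$;\\
-- $\cC$ does not meet the annulus $t/\Lambda\le|z-z_*|\le\Lambda t$;\\
-- the well of energy $z_1$ meets a singular $(z_*,\Lambda t)$--island.

\nl
Since $\cC$ has at most $N$ points, we can choose $t',t''\asymp\tau_0$ as follows. First, $t'\le\tau_0/(10\Lambda)$, and no distance between two points of $\cC$ lies in $[t'/(4\Lambda),4\Lambda t']$. Second, $t''\ge10\Lambda\tau_0$, and no distance from $z_0$ to a point of $\cC$ lies in $[t''/\Lambda,\Lambda t'']$. Increase $z$ from $z_0$, and stop at the first $z_1$ where either $\tau(z_1)=t'$, or $z_1=z_0+t''$ and $\Lambda t''\le c_0\delta$. If $\Lambda t''>c_0\delta$, the first event occurs before $z$ reaches $\max V$, and $z_1-z_0\le2\delta\le C\tau_0$.

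In the second event take $z_*=z_0$ and $t=t''$. The well already met a singular $(z_0,2\tau_0)$--island, so the claim holds.

In the first event there is $z'\in\cC$ with $|z'-z_1|=t'$. Indeed, the set of critical points in the $(z_1,t)$--islands meeting the well changes only when $t$ crosses the distance from $z_1$ to a point of $\cC$. Since $\bar z'\in\cC$, we have $|\Im z'|<t'/(8\Lambda)$. Then $z_*=\Re z'$ and $t=|z_1-z_*|\in[t'/2,t']$ have the required properties.

\smallskip
{\sl Local models.} A non--singular $(z_*,\Lambda t)$--island of degree two which met the well of energy $z_1$ would contain it. So the islands meeting this well are singular or of degree one.

In a singular island of degree $q$, the set $|V-z_*|\le t/\Lambda$ is connected, contains a real point, and is surrounded by an annulus of modulus $(\pi q)^{-1}\ln\Lambda$. Map the unit disk conformally and symmetrically onto the island, sending $0$ to that point. Then $(V-z_*)/(\Lambda t)$ becomes a real Blaschke product of degree $q$. By Gr\"otzsch's theorem its zeros have modulus at most $4\Lambda^{-2/q}$. Dilating by $\Lambda^{1/q}$ and using Koebe's distortion theorem, we get a coordinate $x$ on the island in which
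\begin{equation}\label{model}
V-z_*=t\,(\pm x^q+o(1)),\qquad d\theta=\ell\,(1+o(1))\,dx\qquad\mbox{for }|x|\le4,
\end{equation}
and $|V-z_*|\ge3t$ for $|x|\ge3$. Here $o(1)\to0$ uniformly as $\Lambda\to\infty$, and $\ell\ge ct$ because $V'$ is bounded. Put
$$
T:=J_z(z_1)\asymp\int_{\rm well}(z_1-V)^{-1/2}d\theta,\qquad\cA:=\sum\ell/\sqrt t,
$$
where the sum is over the singular islands meeting the well. By \eqref{model}, $c\sqrt t\le\cA\le CT$.

\smallskip
{\sl A loop around the cluster.} We continue $J$ along the circle $z(s)=z_*+(z_1-z_*)e^{\ii s}$, $0\le s\le2\pi$. For $s=0$, let $\Gamma$ run along the well in both directions and turn around each end as follows. In an island of degree one it follows the curve $|V-z_*|=3t$. In a singular island it follows a small fixed circle around $x=1$ or $x=-1$.

For $s>0$, move the part of $\Gamma$ in each singular island by the map $x\mapsto x\exp(\ii s\chi(|x|)/q)$, where $\chi$ is a smooth cut--off equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. By \eqref{model}, $|z(s)-V|\ge ct$ on the moved contour. Accordingly
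$$J=J^{\rm near}+J^{\rm far},$$
where $J^{\rm near}$ comes from the arcs in $|x|\le4$. The function $J^{\rm far}$ comes from fixed arcs on which $|V-z_*|\ge3t$, so it is holomorphic for $|z-z_*|<2t$. The estimates \eqref{der} hold for $J^{\rm near}$ with $T_0\le C\cA$. They hold for $J^{\rm far}$ with $T_0\le CT$, by Koebe's theorem in the islands of degree one. In particular $|\Delta|\le\lambda^C$ within distance $ct$ of the loop.

Let $Z=(z-z_*)/(z_1-z_*)$. For large $\Lambda$ and $\lambda$, each singular island contributes $\frac{\ell}{\pi\sqrt{2t}}(\mathcal J(Z)+o(1))$ to $J_z^{\rm near}$. Here $\mathcal J$ is the continuation from $Z=1$ of the integral $\int(\pm Z\pm x^q)^{-1/2}dx$ over the well of the model \eqref{model}, cut at $|x|=4$. Up to a function holomorphic for $|Z|<2$,
$$
\mathcal J=a\,Z^{\frac1q-\frac12}\quad\mbox{if }q\ge3,\qquad\mathcal J=-a\ln Z\quad\mbox{if }q=2,\qquad\mbox{with }a>0 .
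$$
For $q\ge3$ this holds because the uncut integral converges and is homogeneous. For $q=2$ the critical point is a maximum and the integral is elementary. In every case the increment of $\mathcal J$ along the loop has {\sl negative} imaginary part, so different islands cannot cancel. There are finitely many models, and $J^{\rm far}$ has no increment. Therefore
\begin{equation}\label{var}
\Big|\oint J_{zz}\,dz\Big|\ge c\,\cA .
\end{equation}

{\sl The lower bound.} Suppose that $|\Delta|\le\kappa T^{n-1}\cA/t$ on the whole loop. As long as $|J_z-T|\le T/2$, the estimates \eqref{der} show that $\mathsf S$ is invertible and that
\begin{equation}\label{small}
|J_{zz}+\cR|\le C\kappa\cA/t,\qquad|\cR|\le C\lambda^{-2}(1+\bar\delta/t)^2T\le C\kappa T/t .
\end{equation}
By continuity, $|J_z-T|\le C\kappa T$ and \eqref{small} hold on the whole loop. Then \eqref{var} gives $\cA\le C\kappa T$. It follows that $J_z^{\rm far}=T(1+O(\kappa))$ on the circle, and hence on the disk which it bounds. So the function $\cR^{\rm far}$, formed from $J^{\rm far}$ as $\cR$ is from $J$, is holomorphic on this closed disk, and $\oint\cR^{\rm far}dz=0$.

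By \eqref{der}, replacing $J^{\rm far}$ by $J$ changes $J_{z\zeta}$ by $O(\cA(1+\bar\delta/t))$ and $\mathsf S$ by $O(\cA)$. Thus $|\cR-\cR^{\rm far}|\le C\kappa\cA/t$ on the loop. Integrating the first inequality of \eqref{small}, we get $|\oint J_{zz}dz|\le C\kappa\cA$. For small $\kappa$ this contradicts \eqref{var}.

Hence $|\Delta|\ge\lambda^{-C}$ at some point of the loop. This point is joined to $z_0$ by a path of length at most $C\tau_0$, along which $\Delta$ continues holomorphically, with the bound $\lambda^C$, in disks of radius $c\tau_0$. A bounded number of applications of the three circles theorem gives $(*)$. This completes the proof of {\bf(a)} and {\bf(b)}.

\Giu
We turn to {\bf part (c)}.

\nl
For $f\in\mathcal B_s$ and $k\in\Z^n_*$ let $\mathsf f_k(y):=(e^{sq|k|}f_{qk}(y))_{1\le q\le n}\in\C^n$. The condition $\inf_k\inf_U|\mathsf f_k|>0$ defines an open subset $\cP'$ of $\mathcal B_s$, and $\cP'\subset\cP$. The derivatives of the maps $\mathsf f_k$ are bounded uniformly in $k$. So, for $t\le1$, the $t$--neighborhood of $\mathsf f_k(U)$ in $\R^{2n}$ has volume at most $Ct^n$.

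We perturb $f$ by adding a constant vector $z_k$ to each $\mathsf f_k$ (and its conjugate to the opposite harmonics). Given a small $\beta>0$, the volume bound allows us to choose $|z_k|\le\beta$ with $\inf_U|\mathsf f_k+z_k|\ge c\beta^2$ for all $k$. So $\cP'$ is dense.

Next, let the $z_k$ be independent and uniformly distributed in the balls $|z_k|\le1/|k|$. This defines a compactly supported probability measure on $\mathcal B_s$. The probability that $\inf_U|\mathsf f_k+z_k|\le\beta|k|^{-4}$ for some $k$ is at most $C\beta^n\sum_k|k|^{-2n}$, which tends to $0$ with $\beta$. So $\cP$ is prevalent.

Finally, let $\Sigma^{t,v}_{k,l}$ be the resonant sets of $h+\frac t2|y|^2+v\cdot y$. They are level sets of the orthogonal projection of $\omega(y)+ty$ on the span of $k$ and $l$. By the coarea formula, for $(t,v)$ ranging in a bounded set,
$$
\iint dt\,dv\int_{\Sigma^{t,v}_{k,l}}\big|k\cdot h''k+t\|k\|^2\big|^{-1/2}\le C\int_Udy\int\big|k\cdot h''k+t\|k\|^2\big|^{-1/2}dt\le C .
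$$
Summing over $k,l$ with the weights $(|k|+|l|)^{-2n-1}$, we obtain (H2), with $\nu=1/2$, for almost all $(t,v)$.

\Giu
It remains to prove {\bf part (d)}. We show that the orbits which leave $U\times\T^2$ occupy a set of measure $\gg\e$.

\nl
Write $\mu=\sqrt\e$, $(y_1,y_2)=(y,\e p)$ and $(x_1,x_2)=(x,\psi)$. In the time $\e t$ the equations of motion and the energy are
$$
x'=p,\quad y'=\sin x,\quad\psi'=y/\mu^2,\quad p'=\mu^{-1}\sin\psi;\qquad E=yp+\cos x+\mu\cos\psi .
$$
Fix $|E|\le1/2$ and, for $y\ne0$, put
$$
X=x+\mu^3y^{-2}\sin\psi,\qquad u=E-\cos X,\qquad Q=u/y .
$$
Let $A\gg L\gg1$; constants may now depend on $L$. We follow an orbit through alternating {\sl excursions}, during which $|u|\ge A\mu$, and {\sl crossings} of the resonance $y=0$. We do so as long as $1/L\le|Q|\le L$ on the excursions.

\smallskip
{\sl Excursions.} We have $X'=Q+O(\mu^3|y|^{-3})$ and $y'=\sin X+O(\mu^3y^{-2})$. With $X$ as independent variable,
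$$
\frac{dQ}{dX}=\frac{\mu^3}{u^4}\,a_1,\qquad\mu^2\frac{d\psi}{dX}=\frac u{Q^2}+\frac{\mu^3}{u^2}\,a_2,
$$
where $a_1,a_2$ are bounded together with their first derivatives in $(Q,\psi)$. The variable $X$ runs between two consecutive simple zeros of $u$, cut at $|u|=A\mu$. So $Q$ changes by $O(A^{-3})$. Since $\max|u|\ge1/2$, {\sl the orbit leaves $U$ if $|Q|<1/5$}.

The variations $\dot Q=\delta Q$ and $\Theta=\mu^2\delta\psi$ satisfy
$$
\Big|\frac{d\dot Q}{dX}\Big|\le\frac{C\mu}{u^4}\big(\mu^2|\dot Q|+|\Theta|\big),\qquad
\Big|\frac{d\Theta}{dX}+\frac{2u\dot Q}{Q^3}\Big|\le\frac{C\mu}{u^2}\big(\mu^2|\dot Q|+|\Theta|\big).
$$
Suppose that initially $|\dot Q_0|\le C$ and $|\Theta_0|\le CA^2\mu^2$. We use Gronwall's inequality and $\int\mu u^{-2}|dX|\le C/A$. On the first half of the excursion we get $|\Theta|\le Cu^2$ and $\dot Q=\dot Q_0+O(1/A)$. On the second half we get $|\Theta|\le C$ and $\dot Q=\dot Q_0+O(1/A+\mu|u|^{-3})$. At the end, therefore,
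\begin{equation}\label{exc}
\Theta=-2Q^{-3}\dot Q_0\int u\,dX+O(1/A),\qquad\mu^2|\dot Q|\le CA^{-3},
\end{equation}
provided $\mu$ is small in terms of $A$. The integral is bounded away from zero.

\smallskip
{\sl Crossings.} Put $y=\mu v$ and divide the time by $\mu$. For fixed $A$ the equations have a regular limit as $\mu\to0$, so the crossing map converges in $C^1$. In the limit, $\varsigma=\sin x=\pm\sqrt{1-E^2}$ is constant and
$$
\psi=\psi_*+\frac{v^2}{2\varsigma},\qquad\frac{dp}{dv}=\frac{\sin\psi}\varsigma,\qquad
Q=p+\frac{\cos\psi}v+\frac{\varsigma\sin\psi}{v^3},\qquad\frac{dQ}{dv}=-\frac{3\varsigma\sin\psi}{v^4},
$$
where $\psi_*$ is a constant. The crossing begins and ends at $|vQ|=A$, with $|v|\asymp A$. By Fresnel's integral the outgoing value of $Q$ is
\begin{equation}\label{kick}
Q_+=Q+\sqrt{2\pi/|\varsigma|}\,\sin(\psi_*\pm\pi/4)+O(A^{-3}),
\end{equation}
with the error estimated in $C^1$ as a function of $(Q,\psi_*)$. We now let $A=A(\mu)\to\infty$ so slowly that these estimates hold for the true system.

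\smallskip
{\sl Iteration.} Call {\sl standard} a graph $Q=Q(\psi)$ over a full period of $\psi$, on the section where a crossing begins, with $|dQ/d\psi|\le A^{-5/2}$. Along a standard curve $d\psi_*/d\psi=1+O(A^{-1/2})$, and the outgoing phase has derivative $O(A^2)$. So \eqref{exc} applies with $\dot Q_0=dQ_+/d\psi$.

By \eqref{exc} and \eqref{kick}, $\mu^2$ times the derivative of the phase at the next crossing is uniformly close to a continuous function of $\psi_*$ which vanishes only where $\cos(\psi_*\pm\pi/4)=0$. Hence, up to a set of arbitrarily small relative measure, the part of the curve where $1/L<|Q_+|<L$ is mapped onto a union of standard curves. On each of them the transported measure is $(1+o(1))$ times a multiple of $d\psi$.

By induction, for any fixed number of crossings, the successive values of $Q$ converge in law, as $\mu\to0$, to a random walk stopped on leaving $1/L<|Q|<L$. Its steps are independent and distributed as $\sqrt{2\pi/|\varsigma|}\,\sin\psi$, with $\psi$ uniform. The unstopped walk is recurrent, so almost surely it enters $(-\frac15,\frac15)$, and it never takes the value $0$. Choosing first the number of crossings and then $L$ large, we conclude that, on each circle $Q={\rm const}\ne0$, the proportion of orbits which leave $U$ tends to $1$.

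\smallskip
Finally, fix $L_0>2$. For small $\e$, the set $\{|E|\le\frac12,\ 2\le p\le L_0\}$ lies in $B\times\T^2$ and has measure $4\pi^2\e\ln(L_0/2)$. Up to a fraction $o(1)$, its points reach the beginning of a crossing in bounded slow time, with $Q=p+o(1)$. The flux of the invariant volume $dy\,dx\,dp\,d\psi$ through that section is $(1+o(1))\,dE\,dQ\,d\psi$. By dominated convergence, all but a fraction $o(1)$ of these points leave $U\times\T^2$, and so belong to $\cN_\e$. Thus $\liminf_{\e\to0}\e^{-1}\meas\cN_\e\ge4\pi^2\ln(L_0/2)$ for every $L_0$, which proves {\bf(d)}.
\qed

\end{document}
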